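# Simulated annealing samples mixed p-spin glasses up to the dynamical threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that simulated annealing samples from the Gibbs measure of every mixed $p$-spin glass without external field, spherical or Ising, at every inverse temperature below the dynamical (conjectured shattering) threshold. It runs in polynomial time and achieves any inverse-polynomial accuracy in total variation. For spherical models this proves the positive half of the conjectured threshold for efficient sampling, and passes the barrier of stochastic localization. The proof extends the derivation of the Cugliandolo–Kurchan equations by Ben Arous, Dembo and Guionnet to identities that hold exactly at finite $N$ and on all time scales.

## 1. Introduction

Let $\Sigma$ be the sphere $\{x\in\mathbb R^N:|x|^2=N\}$ or the cube $\{\pm1\}^N$, with uniform probability measure $\sigma$. Put $R_{xy}=x\cdot y/N$ and $\phi_k(x)=(x/\sqrt N)^{\otimes k}$, so that $\langle\phi_k(x),\phi_k(y)\rangle=R_{xy}^k$. Fix $\gamma_2,\dots,\gamma_{p_*}\ge0$, not all zero, and let
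$$H(x)=\sqrt N\sum_{p=2}^{p_*}\gamma_p\langle g_p,\phi_p(x)\rangle,\qquad \xi(q)=\sum_p\gamma_p^2q^p,\qquad \mu_\beta\propto e^{\beta H}\sigma .$$
The tensors $g=(g_p)$ have independent standard Gaussian entries, so $\mathbb EH(x)H(y)=N\xi(R_{xy})$.

Let $\psi(t)=t/(1+t)$ on the sphere. On the cube let $\psi(t)=\mathbb E\tanh(t+\sqrt t\,G)$, with $G$ standard normal. In both cases $\psi$ is continuous and increasing, and $\psi(t)\sim t$ at $0$. The **dynamical threshold** predicted in [KT, CHS] is
$$\beta_d=\inf_{0<q<1}\sqrt{\psi^{-1}(q)/\xi'(q)} .$$
On the sphere it is the boundary of the condition $\beta^2\xi'(q)<q/(1-q)$ for all $q\in(0,1)$.

**The algorithm.** Let $Q_\beta$ be the lazy Metropolis chain. From $x$ it stays put with probability $1/2$. Otherwise it proposes $y$ and accepts with probability $\min(1,e^{\beta H(y)-\beta H(x)})$. On the cube, $y$ is $x$ with a uniformly chosen spin flipped. On the sphere, $y$ is the radial projection of $x+G/\sqrt N$, with $G\sim\mathcal N(0,I_N)$.

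To anneal to $\beta_*$, start from $\sigma$ and, for $j=1,\dots,T$, run $T$ steps of $Q_{j\beta_*/T}$. Call the law of the output $\rho_T$.

**Theorem 1.** *Let $\beta_*<\beta_d$, on the sphere or on the cube. For every $a>0$ there is $b<\infty$ such that, for all large $N$ and all $T\ge N^b$,*
$$\mathbb E\,\|\rho_T-\mu_{\beta_*}\|_{\rm TV}\le N^{-a}.$$
*On the sphere there are constants $C,c>0$ such that the left side is at most $N^CT^{-1/16}+e^{-cN}$ for all large $N$ and all $T$.*

### Previous results

*Spherical models.* Gheissari and Jagannath [GJ] proved rapid mixing at sufficiently high temperature. The best known range is
$$\beta^2\xi''(q)<(1-q)^{-2}\quad\text{for all }q\in[0,1),$$
whose boundary is called $\beta_{\rm SL}$. Huang, Montanari and Pham [HMP] reached it by algorithmic stochastic localization, and showed that it is a barrier for that method. Huang, Mohanty, Rajaraman and Wu [HMRW] reached it by simulated annealing, with error $e^{-\Omega(N^{1/5})}$.

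Both papers state the conjecture that efficient sampling is possible up to $\beta_d$. The question is still recorded as open in October 2026 [DHMR]. For every pure model $\xi(q)=q^p$ with $p\geq3$ one has $\beta_{\rm SL}<\beta_d$.

*Ising models.* Adhikari, Brennecke, Xu and Yau [ABXY] and Anari, Jain, Koehler, Pham and Vuong [AJKPV] proved rapid mixing at sufficiently high temperature. El Alaoui, Montanari and Sellke [EMS1] gave a sampler in a larger range, with error measured in normalized Wasserstein distance. For pure models the comparison is as follows.

| Pure model | Previous range of $\beta$ | Theorem 1 |
|---|---|---|
| Sphere, $p=3$ | $\sqrt{9/8}$ | $\sqrt{4/3}$ |
| Sphere, $p\to\infty$ | $e/2$ | $\sqrt e$ |
| Cube, $p\to\infty$ | order $(p^3\log p)^{-1/2}$ in total variation; $O(1/p)$ in Wasserstein distance | $(1+o_p(1))\sqrt{2\log p/p}$ |

The Sherrington–Kirkpatrick case $p_*=2$ was settled in 2026 [LSS, DHMR, HLY, OAI]. We claim nothing new for it.

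We do not prove hardness above $\beta_d$. Stable algorithms are known to fail where shattering occurs [EMS1, EMS2]. We also do not prove mixing of a fixed-temperature chain from a uniform start.

### Method

Ben Arous, Dembo and Guionnet [BDG] integrate out the Gaussian disorder against the exact dependence of the dynamics on it. This closes the equations for the correlation function, and concentration of measure gives the limit $N\to\infty$ on bounded time intervals.

We apply this idea to the resolvent of the equilibrium dynamics. The resolvent solves a variational problem, so its dependence on the disorder has an exact expansion whose constants do not grow with the time scale. The resulting identities show that low-degree polynomials, and hence the energy, decorrelate to inverse-polynomial accuracy in polynomial time.

Decorrelation of the energy is all that annealing needs. As in the adiabatic theorem without a gap condition [AE], no Poincaré inequality for the Gibbs measure is required.

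## 2. The resolvent

Fix $\beta_*<\beta_d$ and let $\beta\in[0,\beta_*]$. Until the final proof of Theorem 1, we absorb $\beta$ into the $\gamma_p$ and write $\mu\propto e^H\sigma$. Let $\xi_*$ be the resulting $\xi$ when $\beta=\beta_*$. For some $\theta\in(0,1)$,
$$\psi(\xi'(q))\le\psi(\xi_*'(q))<q\quad(0<q\le1),\qquad \xi''(0)\le1-\theta. \tag{1}$$
All estimates are for large $N$ and are uniform in $\beta$. A sequence is *negligible* if it is $O(N^{-a})$ for every $a$. It is *superpolynomial* if its reciprocal is negligible.

**The planted law** [AC]. Let $w=e^{H-\mathbb EH^2/2}$ and $Z=\int w\,d\sigma$. Define $\mathbf E[\,\cdot\,]=\mathbb E[Z\,\cdot\,]$, with probability $\mathbf P$. These symbols also average over Gibbs samples and dynamics. If $x\sim\mu$, then under $\mathbf P$ the point $x$ is uniform. Given $x$, the tensors $g_p-\sqrt N\gamma_p\phi_p(x)$ are standard Gaussian.

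**An auxiliary dynamics.** Functions may take values in a Euclidean space with norm $|\cdot|$. We write $\|\cdot\|$ for the $L^2(\mu)$ norm and $\bar f=f-\mu(f)$.

On the sphere, $\nabla$ is the Riemannian gradient. On the cube, $\nabla_if(x)=f(x^i)-f(x)$, where $x^i$ is $x$ with spin $i$ flipped. Let $\mathcal E(f)=\mu(|\nabla f|^2)$, with generator $L$, semigroup $P_t$ and stationary reversible process $X_t$. On the sphere $L=\Delta+\nabla H\cdot\nabla$. On the cube, spin $i$ flips at rate $1+\mu(x^i)/\mu(x)$.

For $\lambda>0$ define
$$\Pi=\lambda(\lambda-L)^{-1}=\int_0^\infty\lambda e^{-\lambda t}P_t\,dt,\qquad \|v\|_\lambda^2=\|v\|^2+\mathcal E(v)/\lambda,\qquad D(f)=\mu\langle\bar f,\Pi\bar f\rangle .$$
The spectral theorem gives
$$D(f)=\|\Pi\bar f\|_\lambda^2=\sup_{\|v\|_\lambda\le1}\big(\mu\langle\bar f,v\rangle\big)^2,\qquad \dot D(f):=\lambda\partial_\lambda D(f)=\mathcal E(\Pi f)/\lambda\le D(f). \tag{2}$$
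In particular $\sqrt D$ is a seminorm, $D(f)\le\|f\|^2$, and $D(Mf)\le\|M\|_{\rm op}^2D(f)$ for a constant linear map $M$. Also, $D(f)$ depends linearly on the kernel $\langle f(x),f(y)\rangle$.

For $\lambda=0$ we set $\Pi f=\mu(f)$, allow only constant test functions $v$, and omit all gradient terms.

Put $D_k(\lambda)=\mathbf ED(\phi_k)$. Our main estimate is the following.

**Theorem 2.** *Let $1\le p\le p_*$.*

*(a) On the sphere, $D_p(\lambda)\le C(\sqrt\lambda+e^{-cN})$ for all $\lambda\in(0,1)$.*

*(b) On the cube, $D_p(\lambda_N)$ is negligible whenever $\lambda_N$ is.*

Both parts rest on the next lemma. Regard $\mu$, $\Pi$ and $B_w(f)=\int\langle f,\Pi f\rangle w\,d\sigma$ as functions of the positive weight $w$.

**Lemma 3.** *Let $u=\Pi f$. For a real function $V$ with $\|V\|_\infty\le1/2$,*
$$\frac{B_{w(1+V)}(f)-B_w(f)}Z=\mu\Big(V\big[2\langle f,u\rangle-|u|^2-\lambda^{-1}|\nabla u|^2\big]\Big)+\|\ell_V\|_*^2+O(\|V\|_\infty^3\|f\|^2).$$
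*Here $\ell_V(v)=\mu\big(V[\langle f-u,v\rangle-\lambda^{-1}\langle\nabla u,\nabla v\rangle]\big)$, and $\|\cdot\|_*$ is the norm dual to $\|\cdot\|_\lambda$.*

*Proof.* We have
$$B_w(f)=\sup_h\int\big(2\langle f,h\rangle-|h|^2-\lambda^{-1}|\nabla h|^2\big)w\,d\sigma,$$
and the supremum is attained at $h=u$. Replace $w$ by $w(1+V)$, write $h=u+v$, and divide by $Z$.

The terms without $v$ give $B_w(f)/Z$ plus the first term in the statement. The terms linear in $v$ give $2\ell_V(v)$, because $u$ is optimal at $V=0$. The quadratic terms give $-(1+O(\|V\|_\infty))\|v\|_\lambda^2$. Maximize over $v$ and use $\|\ell_V\|_*\le2\|V\|_\infty\|f\|$. ∎

## 3. The sphere

### 3.1 An exact Cugliandolo–Kurchan identity

Let $x\sim\mu$, and given $x$ let $y,z$ be independent samples of $\Pi(x,\cdot)$. Put
$$m_k(\lambda)=\mathbf ER_{xy}^k=\mathbf E\mu\langle\phi_k,\Pi\phi_k\rangle\in[0,1].$$
Then $D_k=m_k(\lambda)-m_k(0)$.

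For symmetric tensors $S,S'$ of orders $a+b$ and $a+c$, let $[S,S']_x=\langle S\phi_b(x),S'\phi_c(x)\rangle$, where juxtaposition denotes contraction. Then $|[S,S']_x|\le|S||S'|$ and
$$[\phi_{a+b}(y),\phi_{a+c}(z)]_x=R_{yz}^aR_{xy}^bR_{xz}^c .$$
With $\nabla_i$ running over an orthonormal tangent basis at $x$, define
$$\mathcal T_{a,b,c}=\mathbf E\Big([\Pi\phi_{a+b}(x),\Pi\phi_{a+c}(x)]_x+\lambda^{-1}\sum_i[\nabla_i\Pi\phi_{a+b}(x),\nabla_i\Pi\phi_{a+c}(x)]_x\Big).$$

**Proposition 4.** *For $k\ge1$ and $\lambda\ge0$,*
$$\Big(1+\frac{k-2}N\Big)m_k=\frac\lambda k(1-m_k)+\frac{k-1}Nm_{k-2}+\sum_pp\gamma_p^2\big(m_{k+p-2}-m_{k+p}-\mathcal T_{k-1,p-1,1}+\mathcal T_{k,p,0}\big). \tag{3}$$
*The term containing $m_{k-2}$ is absent when $k=1$.*

*Proof.* Self-adjointness and $L\Pi=\lambda(\Pi-I)$ give $\mathbf EL_xR_{xy}^k=\lambda(m_k-1)$. Since $\Delta_xR=-\frac{N-1}NR$ and $|\nabla_xR|^2=(1-R^2)/N$, this reads
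$$\frac\lambda k(m_k-1)=-\Big(1+\frac{k-2}N\Big)m_k+\frac{k-1}Nm_{k-2}+I,\qquad I=\mathbf E\big[R_{xy}^{k-1}\,\nabla H(x)\cdot y/N\big].$$

We compute $I$ by Gaussian integration by parts on the explicit factor $\nabla H$. The derivative falls on the measure $w(x)\sigma(dx)\Pi(x,dy)$. Polarizing Lemma 3, the derivative of $\int f\,\Pi h\,w\,d\sigma$ when $H$ moves in a direction $V$ is
$$Z\mu\Big(V\big[f\,\Pi h+h\,\Pi f-\Pi f\,\Pi h-\lambda^{-1}\nabla\Pi f\cdot\nabla\Pi h\big]\Big). \tag{4}$$
This is $O(Z\|V\|_\infty\|f\|_\infty\|h\|_\infty)$, which justifies the integration by parts.

For fixed points $x,y,z$, the covariance of $H(x)$ with $R_{yz}^{k-1}\nabla H(y)\cdot z/N$ is
$$\mathcal K(x;y,z)=R_{yz}^{k-1}\,\xi'(R_{xy})\,(R_{xz}-R_{xy}R_{yz}).$$
The first term of (4) contributes $\mathbf E\mathcal K(x;x,y)=0$. The second contributes
$$\mathbf E\mathcal K(x;y,x)=\mathbf E\big[R_{xy}^{k-1}\xi'(R_{xy})(1-R_{xy}^2)\big]=\sum_pp\gamma_p^2(m_{k+p-2}-m_{k+p}).$$
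Expanding $\mathcal K$ in monomials, the last two terms contribute $-\sum_pp\gamma_p^2(\mathcal T_{k-1,p-1,1}-\mathcal T_{k,p,0})$. ∎

### 3.2 The overlap becomes small

Decay of the limiting equilibrium correlation is known [DGM, DS]. We need a uniform version with exponential tails. It follows from (3) and the localized concentration argument of [BDG].

**Lemma 5.** *For each $\varepsilon>0$ there are $C,c>0$ such that, for all $k\geq1$ and $\lambda\ge0$,*
$$m_k(\lambda)\le\varepsilon^k+C\lambda+Ce^{-cN},\qquad \mathbf E\mu^{\otimes2}(|R|>\varepsilon)\le Ce^{-cN}.$$

*Proof. Step 1: concentration at a fixed time.* Let $\mathcal C_N(t)=\mathbf ER_{X_0X_t}$. We claim that for fixed $t,\delta>0$,
$$\mathbf P\big(|R_{X_0X_t}-\mathcal C_N(t)|>\delta\big)\le Ce^{-cN}. \tag{5}$$
By rotation invariance we may fix $X_0=x$. Put $f=R_{x\,\cdot}$, so that $|\nabla f|\le N^{-1/2}$.

Let $\mathcal G$ be the event that every $g_p$ has injective norm at most $C\sqrt N$. The standard net bound for Gaussian tensors gives $\mathbf P(\mathcal G^c)\le Ce^{-cN}$, since the planted mean has norm $O(\sqrt N)$.

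On $\mathcal G$ the Riemannian Hessian of $H$ is bounded by a constant $C_0$. The Bakry–Émery estimates [BGL, Theorem 5.5.2] then give $|\nabla P_sf|\le e^{C_0s}N^{-1/2}$. They also give a log-Sobolev inequality for $P_t(x,\cdot)$ whose constant depends only on $C_0$ and $t$. So for $g\in\mathcal G$, the variable $f(X_t)$ is within $\delta/3$ of $P_tf(x)$ except with probability $Ce^{-cN}$.

For $g,g'\in\mathcal G$, Duhamel's formula and $|\nabla(H'-H)|\le C|g'-g|$ give
$$|P'_tf-P_tf|=\Big|\int_0^tP'_{t-s}\big(\nabla(H'-H)\cdot\nabla P_sf\big)ds\Big|\le C_tN^{-1/2}|g'-g| .$$
Extend $g\mapsto P_tf(x)$ from $\mathcal G$ to a function with values in $[-1,1]$ and the same Lipschitz constant. Gaussian concentration now gives (5).

*Step 2: there is no plateau.* The function $\mathcal C_N$ is nonnegative and nonincreasing. We claim that some fixed $t_0$ satisfies $\mathcal C_N(t_0)\le\varepsilon/2$ for all large $N$ and all $\beta\le\beta_*$.

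Suppose not. By Helly's theorem there is a sequence of pairs $(N,\beta)$, with $N\to\infty$ and $\beta$ convergent, along which $\mathcal C_N\to\mathcal C$ pointwise and $q=\mathcal C(\infty)\ge\varepsilon/2$.

Fix $\lambda>0$. By reversibility and (5), the triple $(R_{xy},R_{xz},R_{yz})$ converges in law to $(\mathcal C(t_1),\mathcal C(t_2),\mathcal C(t_1+t_2))$, where $t_1,t_2$ are independent exponential times of rate $\lambda$. As $\lambda\to0$ this tends to $(q,q,q)$.

In the same double limit $\mathbf E\dot D(\phi_j)=\mathbf E[R_{xy}^j-R_{yz}^j]\to0$. By (2) and Cauchy–Schwarz, the gradient terms in $\mathcal T$ vanish. Thus (3) with $k=1$ becomes
$$q=\xi'(q)(1-q^2)-\xi'(q)(q-q^2)=\xi'(q)(1-q).$$
This says $q=\psi(\xi'(q))$, contradicting (1).

*Step 3.* The quantity $\mathbf ER_{X_0X_t}^k=\mathbf E\mu\langle\phi_k,P_t\phi_k\rangle$ is nonincreasing in $t$. By Steps 1 and 2 it is at most $\varepsilon^k+Ce^{-cN}$ for $t_0\le t\le\infty$. This proves the first bound. For the second, use the first with $\lambda=0$ and $\varepsilon/2$. Then apply Markov's inequality with an even $k$ close to $c'N$, for a small $c'>0$. ∎

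### 3.3 Proof of Theorem 2(a)

We subtract (3) at $0$ from (3) at $\lambda$. Write $\Pi\phi_j=M_j+U_j$, where $M_j=\mu(\phi_j)$ and $U_j=\Pi\bar\phi_j$. Then
$$\mathcal T_{a,b,c}(\lambda)-\mathcal T_{a,b,c}(0)=\mathcal Q_{a,b,c}+\mathcal X_{a,b,c}.$$
Here $\mathcal Q$ is defined like $\mathcal T$ with $U_j$ in place of $\Pi\phi_j$, and
$$\mathcal X_{a,b,c}=\mathbf E\big([U_{a+b}(x),M_{a+c}]_x+[M_{a+b},U_{a+c}(x)]_x\big).$$
By (2) and Cauchy–Schwarz,
$$|\mathcal Q_{a,b,c}|\le\sqrt{D_{a+b}D_{a+c}}.$$
Moreover $\mathcal Q_{k-1,1,1}\ge0$, since it is a sum of squares.

To bound $\mathcal X$, write $[U_{a+b},M_{a+c}]_x=\langle U_{a+b},\mathcal M\phi_{b+c}(x)\rangle$, where $\mathcal M$ is a constant linear map of norm at most $|M_{a+c}|$. By Cauchy–Schwarz for the form $\mu\langle\cdot,\Pi\,\cdot\rangle$, its $\mu$-average has absolute value at most
$$|M_{a+c}|\sqrt{D(\phi_{a+b})D(\phi_{b+c})}.$$
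The other term is symmetric. Also $|M_j|^2\le\varepsilon^j+\mu^{\otimes2}(|R|>\varepsilon)$. The triples in (3) have $b+c=p$ and $a+b,a+c\ge k$. So for $\varepsilon<1$, Lemma 5 gives
$$|\mathcal X_{a,b,c}|\le\varepsilon^{k/2}\sqrt{D_p}\big(\sqrt{D_{a+b}}+\sqrt{D_{a+c}}\big)+Ce^{-cN}.$$

Let $A>1$, $\varepsilon=A^{-2}$, $K\geq 1$ and $\mathsf S=\max_{k\le K+p_*}A^kD_k$. Note that $D_0=0$.

In the subtracted identity, move the term $2\gamma_2^2D_k=\xi''(0)D_k$ to the left. Drop the nonpositive terms $-D_{k+p}$ and $-\mathcal Q_{k-1,1,1}$. Every other $D$ or $\mathcal Q$ term in the sum over $p$ is at most $\sqrt{D_iD_j}$ for some $i\ge k$ and $j\ge k+1$. Multiplying by $A^k$, we obtain for $1\le k\le K$
$$(\theta-1/N)A^kD_k\le\big(KA^2/N+7\xi'(1)A^{-1/2}\big)\mathsf S+CA^K(\lambda+e^{-cN}).$$
Fix $A$ large and then $c_1$ small, so that the coefficient of $\mathsf S$ is at most $\theta/2$ whenever $K\le c_1N$. For $k>K$ use $D_k\le m_k$ and Lemma 5. Together these bounds give
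$$\mathsf S\le CA^K\big(A^{-2K}+\lambda+e^{-cN}\big).$$
Decrease $c_1$ so that $A^{2c_1}\le e^c$, and take $K=\min\{\lfloor c_1N\rfloor,\lceil\frac12\log_A(1/\lambda)\rceil\}$. Then $\mathsf S\le C(\sqrt\lambda+e^{-c'N})$. ∎

## 4. The cube

On the cube the generator is not linear in the disorder. We therefore integrate out the couplings of a few spins at a time.

Expand $H=\sum_{I\subset[N]}\sqrt{\tau_I}\,g_Ix_I$, where $x_I=\prod_{i\in I}x_i$ and the $g_I$ are independent standard Gaussians. The $\tau_I$ are determined by $\sum_I\tau_Ix_Iy_I=N\xi(R_{xy})$. They depend only on $|I|$, vanish for $|I|>p_*$, and sum to $N\xi(1)$. Hence, for $i\ne j$,
$$\sum_{I\ni i}\tau_I=O(1),\qquad\sum_{I\ni i,j}\tau_I=O(1/N). \tag{6}$$
Taking the part that is odd in $x_1y_1$ gives
$$\sum_{I\ni1}\tau_Ix_Iy_I=x_1y_1\,\kappa(r),\qquad r=\frac1N\sum_{i\ge2}x_iy_i,\qquad\kappa(r)=\frac N2\big[\xi(r+\tfrac1N)-\xi(r-\tfrac1N)\big]. \tag{7}$$
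The coefficients $\kappa_j$ of the polynomial $\kappa$ are nonnegative and differ from those of $\xi'$ by $o(1)$.

A *modified model* is obtained by decreasing the $\tau_I$ for the sets $I$ that meet a set $S$ of size $O(\log N)$. We require the new values to be invariant under permutations of $S^c$. A modified model has its own $\mu$, $X_t$ and $\mathbf P$. Under its planted law, $x$ is uniform and the variables $g_I-\sqrt{\tau_I}x_I$ are independent standard Gaussians.

### 4.1 The overlap becomes small

We first split an arbitrary measure into well-concentrated pieces, in the spirit of the decompositions in [El].

**Lemma 6.** *Let $\nu$ be a probability measure on a finite set, let $\Phi$ be a vector-valued function with $|\Phi|^2\le\Gamma$, and let $\Lambda>0$ and $\eta\in(0,1)$. Put $\omega=\eta e^{-2\Lambda\Gamma}$. Then $\nu=\omega\sum_j\pi_j+\nu'$, where $\nu'\geq0$ has mass at most $\eta$ and each $\pi_j$ is a probability measure satisfying*
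$$\pi_j\big(e^{\langle u,\Phi-\pi_j(\Phi)\rangle}\big)\le e^{|u|^2/(2\Lambda)}\quad\text{for all }u.$$

*Proof.* Suppose the current remainder $\nu'$ has mass above $\eta$. Let $m$ maximize $\log\nu'(e^{\Lambda\langle m,\Phi\rangle})-\Lambda|m|^2/2$, and let $\pi\propto e^{\Lambda\langle m,\Phi\rangle}\nu'$. The first-order condition is $m=\pi(\Phi)$. Comparing $m$ with $m+u/\Lambda$ gives the stated inequality. Since $|\langle m,\Phi\rangle|\le\Gamma$, we have $\omega\pi\le\nu'$. Subtract $\omega\pi$ and repeat. ∎

**Proposition 7.** *For every $\varepsilon>0$, every sequence of modified models with $\beta=\beta_N\le\beta_*$, and every superpolynomial $T=T_N$, the probability $\mathbf P(|R_{X_0X_T}|>\varepsilon)$ is negligible.*

The proof bounds the time correlation by a reconstruction problem, an idea from [MS].

*Proof.* Let $q\le1$ be the infimum of those $\varepsilon$ for which the statement holds for all such sequences. Suppose $q>0$. By (1), we can choose $q'>q$ and $\delta>0$ such that $q_0=\psi(\xi_*'(q'))$ satisfies $q_0+3\delta<q$. We prove the statement for $\varepsilon=q_0+3\delta$, which is a contradiction.

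Fix $M$ and a set $F\subset S^c$ of size $k=\lceil M\log N\rceil$. Write $x=(z,s)$ with $s\in\{\pm1\}^F$. Split $H=H^0+W$ and $g=(g^0,g^1)$ according to whether $I$ misses or meets $F$. Then $H^0$ is a modified model that depends only on $z$.

Run the $H^0$-dynamics from $x\sim\mu$ for time $T'=T^{1/4}$, and let $Y$ be the $z$-part of the endpoint. The pair $(x,g^0)$ has the planted law of $H^0$. So, given $(g^0,Y)$, the vector $s$ is uniform and independent of $z$. By reversibility, $z$ has law $\nu=P^0_{T'}(Y,\cdot)$.

Two independent samples of $\nu$ are distributed as the stationary $H^0$-dynamics at times $2T'$ apart. Since $q'>q$, there is a negligible $\eta>0$ with
$$\mathbf E\,\nu^{\otimes2}(|z\cdot z'|/N>q')\le\eta^4. \tag{8}$$

For $i\in F$ let $\Phi(z)=(\sqrt{\tau_{I\cup\{i\}}}\,z_I)_{I\subset F^c}$. By symmetry it does not depend on $i$. By (6) and (7), $|\Phi|^2\le\Gamma$ for a constant $\Gamma$, and
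$$\langle\Phi(z),\Phi(z')\rangle=\xi'(z\cdot z'/N)+o(1)\quad\text{uniformly.}$$
Apply Lemma 6 to $\nu$ with $\Lambda=2\Gamma k/c$, where $c=\delta^2/48$. Let $j$ be the label of the component from which $z$ is drawn, sampled given $(g^0,Y,z)$ with fresh randomness. The remainder $\nu'$ has its own label. Let $s'$ be a conditionally independent copy of $s$ given $\mathcal F=\sigma(g,Y,j)$.

*Step 1: the reconstruction problem.* We claim that
$$\mathbf P(|s\cdot s'|/k>q_0+\delta)\le7e^{-ck}+2\eta. \tag{9}$$
Condition on $(g^0,Y,j)$. Outside an event of probability $2\eta$, the label is not that of the remainder and the $\nu^{\otimes2}$-probability in (8) is at most $\eta^3$. Since $\pi_j\le\nu/\omega$, the mean $m=\pi_j(\Phi)$ then satisfies
$$|m|^2\le\xi'(q')+o(1)+\Gamma\omega^{-2}\eta^3\le\xi_*'(q')+o(1).$$

Let $\mathsf P$ be the conditional law of $(s,g^1)$. Given $z\sim\pi_j$ and $s$, the vector $g^1$ is Gaussian with identity covariance. Its mean is $s_i\Phi(z)$ on the block $\{I:I\cap F=\{i\}\}$. On the remaining coordinates its mean has squared norm $O(k^2/N)$, by (6).

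Let $\mathsf Q$ be the law under which these means are $s_im$ and $0$ instead. Put $\mathsf L=d\mathsf P/d\mathsf Q$. A Gaussian integral, followed by Lemma 6 with $u=k(\Phi(z')-m)$, gives
$$E_{\mathsf Q}\mathsf L^2\le2\,\pi_j^{\otimes2}\big(e^{k\langle\Phi(z)-m,\Phi(z')-m\rangle}\big)\le2e^{2\Gamma k^2/\Lambda}=2e^{ck}.$$

Extend each law by its own conditional copy $s'$ of $s$ given $g^1$. Under $\mathsf Q$ the products $s_is_i'$ are independent, with mean $\psi(|m|^2)\in[0,q_0+o(1)]$. By Hoeffding's inequality, the event in (9) has $\mathsf Q$-probability at most $2e^{-k\delta^2/8}=2e^{-6ck}$.

The likelihood ratio of the extended laws is $\mathsf L(s,g^1)\mathsf L(s',g^1)/\bar{\mathsf L}$, where $\bar{\mathsf L}=E_{\mathsf Q}[\mathsf L\mid g^1]$. We have $\mathsf P(\mathsf L>e^{2ck})\le2e^{-ck}$ and $\mathsf P(\bar{\mathsf L}<e^{-ck})\le e^{-ck}$. So the ratio is at most $e^{5ck}$ outside an event of $\mathsf P$-probability $5e^{-ck}$. This proves (9).

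*Step 2: slow functions are almost $\mathcal F$-measurable.* Let $f(x)=(s/\sqrt k)^{\otimes n}$ with $n$ even, and let $h=P_Tf$. Then $|h|\le1$ and $\mathcal E(h)\le1/T$.

Let $\mathbf P^0$ be the law under which $(x,g^0)$ and the $H^0$-dynamics are as before, but $g^1$ is an independent standard Gaussian vector. Then $d\mathbf P/d\mathbf P^0=e^{W(x)-\mathbb EW^2/2}$, and $\mathbb EW^2=O(\log N)$. By Cauchy–Schwarz, every random variable $0\le\chi\le4N$ satisfies
$$\mathbf E^0\chi\le N^{O(1)}(\mathbf E\chi)^{1/2},\qquad\mathbf E\chi\le N^{O(1)}(\mathbf E^0\chi)^{1/2}. \tag{10}$$
In particular $\mathbf E^0|\nabla h(x)|^2\le N^{O(1)}T^{-1/2}$.

Under $\mathbf P^0$, given $g$, the $H^0$-dynamics started at $x$ is stationary. Let $\tilde h(z)$ be the uniform average of $h(z,s)$ over $s$. A stationary reversible process satisfies $E|h(X_0)-h(X_t)|^2\le2t\mathcal E(h)$. Combining this with the Efron–Stein inequality in $s$ gives
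$$\mathbf E^0|h(x)-\tilde h(Y)|^2\le(4T'+2)\,\mathbf E^0|\nabla h(x)|^2 .$$
The right side is negligible. By (10), $\mathbf E|h(x)-\tilde h(Y)|^2$ is negligible too.

Let $\hat f,\hat h$ be the conditional expectations of $f(x),h(x)$ given $\mathcal F$ under $\mathbf P$. Since $\tilde h(Y)$ is $\mathcal F$-measurable, $\mathbf E|h-\hat h|^2$ is negligible. Hence, up to a negligible error that is uniform in $n$,
$$\mathbf E\langle f,h\rangle=\mathbf E\langle\hat f,\hat h\rangle\le\tfrac12\mathbf E|\hat f|^2+\tfrac12\mathbf E|h|^2.$$
Also $\mathbf E|h|^2\le\mathbf E\langle f,h\rangle$, because $P_{2T}\le P_T$ as operators. Write $R^F$ for the overlap of $X_0$ and $X_T$ restricted to $F$ and normalized by $|F|$. We have shown
$$\mathbf E(R^F)^n=\mathbf E\langle f,h\rangle\le\mathbf E(s\cdot s'/k)^n+\text{negligible}. \tag{11}$$

*Step 3.* Let $n$ be the largest even integer with $(q_0+\delta)^n\ge e^{-ck}$. The overlap $R^{S^c}$ is the average of $R^F$ over all $k$-subsets $F$ of $S^c$. By symmetry, Jensen's inequality, (9) and (11),
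$$\mathbf E(R^{S^c})^n\le\mathbf E(R^F)^n\le9(q_0+\delta)^n.$$
Markov's inequality gives $\mathbf P(|R^{S^c}|>q_0+2\delta)\le CN^{-c'M}$, with $c'>0$ independent of $M$. Since $M$ is arbitrary and $R_{X_0X_T}-R^{S^c}=o(1)$, the statement holds for $\varepsilon=q_0+3\delta$. ∎

The sequences in Proposition 7 are arbitrary. So the bound is uniform over $\beta\le\beta_*$ and over all times in $[T_N,\infty]$, where time $\infty$ means two independent Gibbs samples.

### 4.2 Proof of Theorem 2(b)

We use the cavity interpolation of [Ta]. For $t\in[0,1]$, multiply by $t$ every $\tau_I$ with $1\in I$. This gives a modified model with planted expectation $\mathbf E_t$. Put $\mathcal D(f)=\mathbf E_tD(f)$ and $\dot{\mathcal D}=\lambda\partial_\lambda\mathcal D$.

Using the original $\tau_I$, let
$$\Psi(x)=(\sqrt{\tau_I}\,x_I)_{I\ni1},\qquad\zeta_k(x)=\big((x_2,\dots,x_N)/\sqrt N\big)^{\otimes k}.$$
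By (7), their kernels are $x_1y_1\kappa(r)$ and $r^k$.

Let $A\geq2$ be a constant to be chosen, and put $\varepsilon=A^{-2}$. In this subsection $C$ does not depend on $A$ or $k$. We consider all $\lambda\le\sqrt{\lambda_N}$. Let $x\sim\mu$ and $y\sim\Pi(x,\cdot)$. By Proposition 7, the planted probability that $|r|>\varepsilon$ is negligible. This holds uniformly in $t$ and $\lambda$, including $\lambda=0$.

**Lemma 8.** *For $k\geq0$ and $f\in\{\zeta_k,x_1\zeta_k\}$,*
$$-e(f)\le\partial_t\mathcal D(f)\le(1+\theta/2)\,\mathcal D(\Psi\otimes f)+e(f),$$
*where $e(f)=C\big(\varepsilon\mathcal D(f)+\varepsilon^k\mathcal D(\Psi)+\dot{\mathcal D}(f)\big)+\eta$, and $\eta$ is negligible uniformly in $k,t,\lambda$.*

*Proof.* Realize the interpolation by a Brownian motion $\mathsf W_t$, so that $dw_t=w_t\langle\Psi,d\mathsf W_t\rangle$. By Itô's formula and Lemma 3,
$$\partial_t\mathbb EB_{w_t}(f)=\mathbf E_t\|\ell\|_*^2,\qquad\ell(v)=\mu\big(\langle\Psi\otimes(\bar f-U),v\rangle-\lambda^{-1}\langle\Psi\otimes\nabla U,\nabla v\rangle\big),$$
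where $U=\Pi\bar f$. The stochastic integral has mean zero, since its integrand is $O(Z)$.

Constants and mean-zero functions are orthogonal for $\|\cdot\|_\lambda$. Therefore $\|\ell\|_*^2=|\mu(\Psi\otimes(\bar f-U))|^2+\|\ell^\circ\|_*^2$, where $\ell^\circ$ is the restriction of $\ell$ to mean-zero functions. At $\lambda=0$ the same quantity is $|\mu(\Psi\otimes\bar f)|^2$. Subtracting gives the exact identity
$$\partial_t\mathcal D(f)=\mathbf E_t\Big[\|\ell^\circ\|_*^2+|\mu(\Psi\otimes U)|^2-2\big\langle\mu(\Psi\otimes\bar f),\mu(\Psi\otimes U)\big\rangle\Big]. \tag{12}$$
By (2) and the triangle inequality,
$$\|\ell^\circ\|_*\le D(\Psi\otimes f)^{1/2}+|\mu(f)|D(\Psi)^{1/2}+D(\Psi\otimes U)^{1/2}+C\dot D(f)^{1/2}. \tag{13}$$

We have $|\kappa(r)|\le C\varepsilon$ for $|r|\le\varepsilon$, as well as $|U|\le2$ and $\|U\|^2\le D(f)$. Hence the following bounds hold up to errors of negligible expectation:
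$$|\mu(f)|^2\le\varepsilon^k,\qquad|\mu(\Psi\otimes\bar f)|^2\le2|\mu(\Psi\otimes f)|^2+2|\mu(\Psi)|^2|\mu(f)|^2\le C\varepsilon^{k+1},$$
$$D(\Psi\otimes U)+|\mu(\Psi\otimes U)|^2=\iint x_1y_1\kappa(r)\langle U(x),U(y)\rangle\,\mu(dx)\Pi(x,dy)\le C\varepsilon D(f).$$

Cauchy–Schwarz in each coordinate gives $|\mu(\Psi\otimes U)|^2\le D(\Psi)D(f)$. So, up to the same kind of error, the last term of (12) has absolute value at most
$$C\sqrt{\varepsilon^{k+1}D(\Psi)D(f)}\le C\big(\varepsilon D(f)+\varepsilon^kD(\Psi)\big).$$
The other two terms of (12) are nonnegative, which proves the lower bound. For the upper bound, square (13) using $(u+v)^2\le(1+\theta/2)u^2+(1+2/\theta)v^2$. ∎

Fix $M$ and let $K=\lceil M\log N\rceil$. Define
$$a_k=\mathcal D(\zeta_k),\quad b_k=\mathcal D(x_1\zeta_k),\qquad\mathsf a(t)=\sum_{k=0}^KA^ka_k,\quad\mathsf b(t)=\sum_{k=0}^KA^{k+1}b_k.$$
Note that $a_0=0$, and that $a_k\le\varepsilon^k$ up to a negligible error. Linearity in the kernel gives
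$$\mathcal D(\Psi\otimes x_1\zeta_k)=\sum_j\kappa_ja_{k+j},\qquad\mathcal D(\Psi)=\sum_j\kappa_jb_j\le CA^{-2}\mathsf b .$$
Here $\kappa_0=o(1)$ and $\kappa_1\le1-\theta+o(1)$. Summing Lemma 8 with the weights above yields
$$\partial_t\mathsf b\le(1-\theta/2)\mathsf a+\mathsf e,\qquad\partial_t\mathsf a\ge-\mathsf e,\qquad\mathsf e=\frac CA(\mathsf a+\mathsf b)+C\lambda\partial_\lambda(\mathsf a+\mathsf b)+O(A^{-K}). \tag{14}$$
The last term absorbs the $a_k$ with $k>K$ and all negligible errors. Its implied constant may depend on $A$.

At $t=0$, spin 1 flips independently at rate 2. So $-L\ge4$ on functions that are odd in $x_1$. Thus $b_k\le\lambda$, and $\mathsf b(0)$ is negligible.

At $t=1$ all spins are exchangeable, so $\mathcal D(\phi_{k+1})=\mathcal D(x_1\phi_k)$. The coordinates of $\zeta_{k+1}$ are among those of $\phi_{k+1}$. Expanding the kernel $x_1y_1(r+x_1y_1/N)^k$ gives
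$$a_{k+1}\le D_{k+1}\le b_k+\sum_{j=1}^k(k/N)^j(a_{k-j}+b_{k-j}). \tag{15}$$
Since $K/N\to0$, it follows that $\mathsf a(1)\le(1+o(1))\mathsf b(1)$.

Put $\mathsf E=\mathsf b(0)+\int_0^1\mathsf e\,dt$. Integrating (14) gives
$$\sup_t\mathsf b\le(1-\theta/2)\sup_t\mathsf a+\mathsf E,\qquad\sup_t\mathsf a\le(1+o(1))\sup_t\mathsf b+\mathsf E.$$
Hence $\sup_t(\mathsf a+\mathsf b)\le C\mathsf E$. Now fix $A$ large enough to absorb the first term of $\mathsf e$. With $\mathsf S(\lambda)=\int_0^1(\mathsf a+\mathsf b)\,dt$ we obtain
$$\mathsf S\le\sup_t(\mathsf a+\mathsf b)\le C\lambda\mathsf S'+\Delta_N\qquad(0<\lambda\le\sqrt{\lambda_N}), \tag{16}$$
where $\Delta_N=O(A^{-K})$ does not depend on $\lambda$.

By (16), the function $\lambda^{-1/C}(\mathsf S-\Delta_N)$ is nondecreasing. Since $\mathsf S\le N^{O(1)}$,
$$\mathsf S(\lambda_N)\le\Delta_N+\lambda_N^{1/(2C)}\,\mathsf S(\sqrt{\lambda_N})=O(A^{-K}).$$
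By (2) we have $\lambda\mathsf S'\le\mathsf S$. So (16) and (15) give $D_p(\lambda_N)=O(A^{-K})=O(N^{-M\log A})$. As $M$ is arbitrary, this proves Theorem 2(b). ∎

## 5. From relaxation to sampling

We first pass from the auxiliary dynamics to the Metropolis chain $Q$.

**Lemma 9.** *For $T\ge1$, $\ \mathbf E\|Q^T\bar\phi_p\|^2\le CT^{-1/4}+C\sqrt{ND_p(T^{-1/2})}$.*

*Proof.* The proposal is symmetric, so $Q$ is reversible. It is lazy, so its spectrum lies in $[0,1]$. Let $h=Q^{2T}\bar\phi_p$. Then $|h|\le2$ and $\mu\langle h,(I-Q)h\rangle\le1/(4T)$.

Let $x\sim\mu$, let $y$ be the proposed point, and let $\alpha$ be its acceptance probability. The last bound gives $\mathbf E[\alpha|h(x)-h(y)|^2]\le1/T$.

Under $\mathbf P$, given $x$ and $y$, the variable $H(x)-H(y)$ is Gaussian with mean $v$ and variance $2v$, where
$$v=N(\xi(1)-\xi(R_{xy}))\le\xi'(1)|x-y|^2/2 .$$
On the cube $|x-y|^2=4$, and on the sphere $|x-y|^2\le4|G|^2/N$. Hence $\mathbf E[1/\alpha]\le1+\mathbf Ee^{2v}\le C$. By Cauchy–Schwarz,
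$$\delta_T:=\mathbf E|h(x)-h(y)|^2\le CT^{-1/2}.$$

On the cube let $\tilde h=h$. On the sphere let $\tilde h(x)=E_Gh(y)$, which is a Gaussian convolution. Its Euclidean partial derivatives are $\sqrt N\,E_G[G_i(h(y)-h(x))]$, to which we apply Bessel's inequality. In both cases
$$\mathbf E\|h-\tilde h\|^2\le\delta_T,\qquad\mathbf E\,\mathcal E(\tilde h)\le N\delta_T .$$
By (2) with $\lambda=T^{-1/2}$,
$$\mathbf E\|Q^T\bar\phi_p\|^2=\mathbf E\mu\langle\bar\phi_p,h\rangle\le\sqrt{\delta_T}+\sqrt{D_p(\lambda)\,(4+N\delta_T/\lambda)}.\qquad∎$$

Next we remove the planting, using Talagrand's convexity argument [Ta].

**Lemma 10.** $\mathbb EZ^{-2}\le C$.

*Proof.* Choose $\varepsilon$ so that $\xi(R)\le(1-\theta/2)R^2/2$ for $|R|\le\varepsilon$. Let
$$J=Z\,\mu^{\otimes2}\big((1+NR^2)1_{|R|\le\varepsilon}\big).$$
Under $\sigma^{\otimes2}$ the variable $\sqrt NR$ is subgaussian with variance proxy 1. Therefore
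$$\mathbf EJ=\sigma^{\otimes2}\big((1+NR^2)e^{N\xi(R)}1_{|R|\le\varepsilon}\big)\le C.$$
Also $\mathbf P(Z<1/4)\le1/4$. By Lemma 5 or Proposition 7, $\mathbf E\mu^{\otimes2}(|R|>\varepsilon)$ is negligible. So, for a large constant $C_1$, the event
$$\mathcal G=\{Z\ge1/4,\ J\le C_1,\ \mu^{\otimes2}(|R|>\varepsilon)\le1/N\}$$
has $\mathbf P(\mathcal G)\ge1/2$.

On $\mathcal G$ we have $Z\le2C_1$, so $\mathbb P(\mathcal G)\ge1/(4C_1)$. On $\mathcal G$ we also have
$$|\nabla_g\log Z|^2=N\mu^{\otimes2}(\xi(R))\le\xi(1)(4C_1+1).$$
Since $\log Z$ is convex in $g$, it follows that $\log Z(g)\ge-\log4-C\operatorname{dist}(g,\mathcal G)$ for every $g$. Gaussian concentration for $\operatorname{dist}(g,\mathcal G)$ completes the proof. ∎

**Proof of Theorem 1.** We now restore $\beta$. Let $\mu_j$ and $Q_j$ be the Gibbs measure and Metropolis kernel at inverse temperature $j\beta_*/T$. Let $\|\cdot\|_j$ be the $L^2(\mu_j)$ norm and $|\cdot|_1$ the total mass norm of a signed measure. Markov kernels contract $|\cdot|_1$, and $\mu_0=\sigma$. Telescoping gives
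$$|\rho_T-\mu_T|_1\le\sum_{j=1}^T\big|(\mu_{j-1}-\mu_j)Q_j^T\big|_1 .$$
We have $\partial_\beta\mu_\beta=(H-\mu_\beta(H))\mu_\beta$ and $|\partial^2_\beta\mu_\beta|_1\le2\|H\|_\infty^2$. Taylor's formula and reversibility of $Q_j$ therefore give, for every $g$,
$$|\rho_T-\mu_T|_1\le\frac{\beta_*}T\sum_{j=1}^T\big\|Q_j^T(H-\mu_j(H))\big\|_j+\frac{\beta_*^2\|H\|_\infty^2}T. \tag{17}$$

Let $\Theta_j^2=\sum_p\|Q_j^T(\phi_p-\mu_j(\phi_p))\|_j^2$. Since $H$ is linear in the $\phi_p$, the $j$th norm in (17) is at most $C\sqrt N|g|\Theta_j$. Also $\|H\|_\infty\le C\sqrt N|g|$. With $Z$ and $\mathbf E$ taken at stage $j$, Hölder's inequality and Lemma 10 give
$$\mathbb E[|g|\Theta_j]\le(\mathbb E|g|^4)^{1/4}(\mathbb EZ^{-2})^{1/4}(\mathbf E\Theta_j^2)^{1/2}\le N^C(\mathbf E\Theta_j^2)^{1/2}.$$
Combining this with Lemma 9,
$$\mathbb E\|\rho_T-\mu_{\beta_*}\|_{\rm TV}\le N^C\Big(T^{-1/8}+\max_p\sup_{\beta\le\beta_*}D_p(T^{-1/2})^{1/4}\Big).$$

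On the sphere, Theorem 2(a) gives the stated bound.

On the cube, Theorem 2(b) shows that the error is negligible for every superpolynomial $T_N$. Suppose that for some $a$ no exponent $b$ works. Then there are $N_1<N_2<\cdots$ and $T_{N_i}\ge N_i^{\,i}$ for which the error exceeds $N_i^{-a}$. These times extend to a superpolynomial sequence, which is a contradiction. ∎

**Remark.** The spherical result also holds for annealed Langevin diffusion, the process studied in [HMRW], run with the schedule above. Replace $Q^T$ by $P_T$, and replace Lemma 9 by the spectral bound $\|P_T\bar f\|^2\le D(f)$ at $\lambda=1/T$.
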